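\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rmk}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\p}{\partial}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The Gelfand problem on generic domains]{The three-dimensional Gelfand problem on generic star-shaped domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the global bifurcation diagram of the Dirichlet problem for $-\Delta u=\lambda e^u$ on a generic star-shaped domain in $\R^3$. Such a domain carries a finite, odd number of singular solutions, each with exactly one singular point. The large classical solutions form finitely many arcs, one converging to each singular solution, and $\lambda$ oscillates along each arc at a universal rate. The problem has infinitely many classical solutions at the values of $\lambda$ belonging to singular solutions, and finitely many at all other values. This extends Gelfand's description of the ball to domains without symmetry.

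The proof rests on an index principle: every singular point lowers the Fredholm index of the linearized problem by one, and this count is attained on generic domains. We also show that on every smooth strictly star-shaped domain, unbounded sequences of solutions blow up only at finitely many points, with one radial bubble at each. In particular, every such domain carries a singular solution.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the set of all solutions of the \textbf{Gelfand problem}
\begin{equation}\label{G}
-\Delta u=\lambda e^u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\p\Omega,\qquad\lambda>0,
\end{equation}
where $\Omega\subset\R^3$ is a bounded smooth domain. The equation models thermal ignition and isothermal gas spheres; see \cite{Ch,Du}. We write $\cS(\Omega)\subset(0,\infty)\times C(\bar\Omega)$ for the set of classical solutions $(\lambda,u)$.

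The nonlinearity is supercritical, and classical solutions can converge to unbounded ones. The model example is
\[
\lambda=2,\qquad u=-2\log|x|\quad\text{in }B_1 .
\]
All classical solutions in the ball are radial \cite{GNN}, and I.~M.~Gelfand \cite{Ge} described them by a phase plane analysis; see also D.~Joseph and T.~Lundgren \cite{JL}. They form one curve, which starts at $(0,0)$ and spirals into this singular solution. Hence there are infinitely many classical solutions for $\lambda=2$, and finitely many for any other $\lambda$.

Without symmetry there is no phase plane. E.~N.~Dancer \cite{Da2} proved that the Morse index is still unbounded along the branch starting at $(0,0)$, so that the branch has infinitely many turning or bifurcation points. This leaves open a longstanding question. Does the branch converge to a singular solution, and is there a value of $\lambda$ with infinitely many solutions?

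We show that both answers are affirmative on generic star-shaped domains, and we describe all the large solutions.

\subsection{Main result for generic domains}
Let $\cD$ be the set of smooth strictly star-shaped domains
\[
\Omega=\{r\omega:\ \omega\in\Sp,\ 0\le r<R(\omega)\},\qquad 0<R\in C^\infty(\Sp),
\]
with the $C^\infty$ topology on $R$. Up to translation, it contains all bounded smooth convex domains. A property holds for \textbf{generic} $\Omega$ if it fails only on a countable union of nowhere dense subsets of $\cD$.

A \textbf{solution with $k$ singular points} $p_1,\dots,p_k\in\Omega$ is a pair $(\lambda,u)$ such that $u$ is smooth on $\bar\Omega\setminus\{p_1,\dots,p_k\}$, satisfies \eqref{G} there, and
\begin{equation}\label{sing}
u(x)=\log\frac{2}{\lambda|x-p_i|^2}+O(|x-p_i|)\qquad\text{as }x\to p_i .
\end{equation}
It is a \textbf{singular solution} if $k\ge1$. By Theorem \ref{compact} below, no other kind of singularity arises in limits of classical solutions. The \textbf{scale} of a classical solution is
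\[
\mu=\big(\lambda\max_\Omega e^u\big)^{-1/2}.
\]

\begin{thm}\label{main}
The following hold for generic $\Omega\in\cD$.
\begin{enumerate}
\item There are finitely many singular solutions $(\lambda_1,u_1),\dots,(\lambda_N,u_N)$. The number $N$ is odd, and each $u_i$ has exactly one singular point.
\item For some $\mu_0>0$, the classical solutions of scale less than $\mu_0$ form $N$ disjoint arcs, each parametrized by $\mu\in(0,\mu_0)$. As $\mu\to0$ along the $i$-th arc, $u\to u_i$ smoothly away from the singular point, and
\[
\lambda=\lambda_i+\alpha_i\,\mu^{1/2}\cos\Big(\frac{\sqrt7}{2}\log\mu+\theta_i\Big)+o(\mu^{1/2})
\]
with constants $\alpha_i>0$ and $\theta_i\in\R$.
\item $\cS(\Omega)$ is a one-dimensional real-analytic manifold with finitely many components. The component starting at $(0,0)$ ends in one of the arcs in (2).
\item Problem \eqref{G} has infinitely many classical solutions if and only if $\lambda\in\{\lambda_1,\dots,\lambda_N\}$.
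\end{enumerate}
\end{thm}

\subsection{An index principle for singular points}
At a solution with $k$ singular points we linearize \eqref{G}, allowing both $\lambda$ and the singular points to move. We call the result the \textbf{augmented Jacobi operator}; see Definition \ref{aug}.

\begin{thm}\label{principle}
At a solution with $k\ge0$ singular points, the augmented Jacobi operator is Fredholm of index $1-k$. For generic $\Omega\in\cD$ it is surjective at every solution. In particular, no solution on a generic domain has more than one singular point.
\end{thm}

\subsection{Compactness on every star-shaped domain}
The next result needs no genericity. For $\mu>0$, let $U_\mu$ be the radial solution of $-\Delta U=e^U$ in $\R^3$ with $U_\mu(0)=-2\log\mu$.

\begin{thm}\label{compact}
Let $\Omega\in\cD$, and let $(\lambda_j,u_j)\in\cS(\Omega)$ satisfy $\max u_j\to\infty$. Along a subsequence, $\lambda_j\to\lambda>0$ and $u_j\to u$ in $C^\infty_{\rm loc}(\bar\Omega\setminus\{p_1,\dots,p_k\})$, where $(\lambda,u)$ is a singular solution with singular points $p_1,\dots,p_k$.

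Moreover, for each $i$ there are critical points $x_j\to p_i$ of $u_j$ and numbers $\mu_j\to0$ such that, in a fixed neighborhood of $p_i$,
\begin{equation}\label{profile}
|u_j(x)+\log\lambda_j-U_{\mu_j}(x-x_j)|\le C|x-x_j|^{3/2}.
\end{equation}
\end{thm}

\begin{cor}\label{exist}
Every $\Omega\in\cD$ carries a singular solution.
\end{cor}

\begin{rmk}
We do not know whether every $\Omega\in\cD$ has a value of $\lambda$ with infinitely many classical solutions. We make no claim in dimensions four and higher, where singular sets need not be discrete.
\end{rmk}

\subsection{Proof strategy}
The key idea comes from the work of X.~Li \cite{Li} on harmonic maps with generic boundary data, which builds on Y.~Li and Z.~Wang \cite{LW} and on A.~Carlotto, Y.~Li and Z.~Wang \cite{CLW}. One places the Jacobi operator on a weighted space enlarged by translations, reads off its index from the singularity model, and removes the cokernel by boundary perturbations and unique continuation. Configurations of negative index then disappear generically. Here the model is $\log(2/|x|^2)$. Its link has Morse index one, and this is the cost of a singular point in Theorem \ref{principle}. The parameter $\lambda$ pays for exactly one such point.

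Two further arguments turn this count into a statement about classical solutions.
\begin{itemize}
\item Strong compactness is a standing assumption in \cite{Li}, and here it has to be proved. The monotone quantity for \eqref{G} is not coercive, so it does not directly prevent concentration along rays. We show that monotonicity would force such a ray to have mass $4\pi$ per unit length, while a Pohozaev identity on $\Sp$ would force $8\pi$.
\item We desingularize a nondegenerate singular solution, with estimates that are uniform in the scale. The leading term of $\lambda$ might a priori vanish. We show that it does not, because the two oscillating radial Jacobi fields have nonzero Wronskian.
\end{itemize}

\subsection{History and related results}
Infinitely many turning points for nonradial supercritical problems were found in \cite{Da1,Da2}, and E.~N.~Dancer and A.~Farina \cite{DF} treated \eqref{G} in dimensions $3$ to $9$. These results rest on Liouville theorems for solutions of finite Morse index. They do not identify a limit of the branch, or a value of $\lambda$ that is attained infinitely often. For power nonlinearities on balls, the rate of oscillation was computed by C.~Budd and J.~Norbury \cite{BN}.

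M.-F.~Bidaut-V\'eron and L.~V\'eron \cite{BVV} determined the behavior of isolated singularities satisfying $e^u\le C|x|^{-2}$. Their models include a conformal family of nonradial profiles, which do not satisfy \eqref{sing}. Solutions with one singular point were constructed by perturbation of the radial one by Y.~R\'eba\"i \cite{Re} and, on domains close to a ball in dimensions at least four, by J.~D\'avila and L.~Dupaigne \cite{DD}. Partial regularity and blow-up of stationary solutions in dimension three were studied by F.~Da~Lio \cite{DL} and by F.~Da~Lio and A.~Hyder \cite{DH}; the monotonicity formula below belongs to that theory. Generic nondegeneracy of classical solutions under perturbations of the domain goes back to J.-C.~Saut and R.~Temam \cite{ST}. To our knowledge, Theorem \ref{main} and Corollary \ref{exist} are new even for convex domains.

\subsection{Organization of the paper}
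Section \ref{s:pre} collects preliminaries. Sections \ref{s:index} and \ref{s:meager} prove Theorem \ref{principle}. Section \ref{s:glue} describes the classical solutions near a nondegenerate singular one, and Section \ref{s:proof} proves Theorem \ref{main} and Corollary \ref{exist}. Appendix \ref{a:hom} treats almost homogeneous solutions and entire solutions. Appendix \ref{a:comp} proves Theorem \ref{compact}. The appendices use only Section \ref{s:pre} and Corollary \ref{local}.

\section{Preliminaries}\label{s:pre}
We put $\ell=\log\lambda$ and $w=u+\ell$. Then \eqref{G} becomes
\begin{equation}\label{eq}
\Delta w+e^w=0,
\end{equation}
with $w=\ell$ on $\p\Omega$. By the maximum principle $u>0$ in $\Omega$, and $\p_\nu w<0$ on $\p\Omega$, where $\nu$ is the outer normal.

\subsection{Radial solutions}
Let $r=|x|$, $S=\log(2/r^2)$, $U=U_1$ and $U_0=S$. Thus $U_\mu(x)=U(x/\mu)-2\log\mu$ for $\mu>0$, and $U'<0$ for $r>0$. Set
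\[
\beta=\tfrac{\sqrt7}{2},\qquad \gamma=-\tfrac12+i\beta .
\]
As a function of $\log r$, the difference $y=U-S$ solves $y''+y'+2(e^y-1)=0$ and tends to the focus $y=0$. This gives the classical expansion \cite{Ch,JL}
\begin{equation}\label{Uasy}
U-S=\Rea(Br^{\gamma})+O(r^{-1})\quad\text{as }r\to\infty,\qquad B\in\mathbb C\setminus\{0\},
\end{equation}
which may be differentiated. In particular,
\begin{equation}\label{Ubd}
e^{U_\mu}\le \frac{C}{(r+\mu)^{2}},\qquad |e^{U_\mu}-e^S|\le \frac C{r^{2}}\Big(\frac{\mu}{r+\mu}\Big)^{1/2}.
\end{equation}

\subsection{The monotonicity formula}
For a smooth solution $w$ of \eqref{eq} near $\overline{B_r(x)}$, define
\begin{gather*}
A(x,r)=\frac1{4\pi r^2}\int_{\p B_r(x)}w+2\log r,\qquad M(x,r)=\frac1r\int_{B_r(x)}e^w,\\
E(x,r)=\frac1{2r}\int_{B_r(x)}|\nabla w|^2-M(x,r)+8\pi A(x,r).
\end{gather*}
These quantities are invariant under the scaling $w\mapsto w(s\,\cdot)+2\log s$. The value of $E(0,r)$ for $S$ is $\Theta:=8\pi\log2$.

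The \textbf{cylindrical form} of $w$ about $x$ is $v(t,\omega)=w(x+e^t\omega)+2t$. It satisfies
\begin{equation}\label{cyl}
v_{tt}+v_t+\Delta v+e^v-2=0 .
\end{equation}
On $\R\times\Sp$, the symbols $\nabla$ and $\Delta$ always refer to $\Sp$.

The tensor $T=\nabla w\otimes\nabla w-(\frac12|\nabla w|^2-e^w)I$ is divergence free. We integrate over $B_r(x)$ the equation \eqref{eq} and the divergence of $T$ applied to the dilation and translation fields. With $r=e^t$, this gives
\begin{gather}
4\pi r\p_rA=8\pi-M,\qquad E=8\pi+\int_{\Sp}\Big(\tfrac12|\nabla v|^2-\tfrac12v_t^2-e^v+2v\Big),\label{ham}\\
\int_{\Sp}(v_t-2)\nabla v+\Big(\tfrac12(v_t-2)^2-\tfrac12|\nabla v|^2+e^v\Big)\omega=0.\label{flux}
\end{gather}
Differentiating the formula for $E$ and using \eqref{cyl}, we get
\begin{equation}\label{mono}
r\p_rE=\int_{\Sp}v_t^2\ \ge\ 4\pi(r\p_rA)^2 .
\end{equation}
Hence, for $s<r$ and a fixed center,
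\begin{equation}\label{MA}
\int_s^r(M-8\pi)^2\frac{d\rho}{\rho}\le4\pi\big(E(r)-E(s)\big),\qquad |A(r)-A(s)|^2\le\big(E(r)-E(s)\big)\log\frac rs .
\end{equation}

\subsection{Weighted Sobolev spaces}
For $\mu\ge0$ and $0<\sigma\le3/2$, put $\varrho=r^{3/2}(r+\mu)^{\sigma-3/2}$ and
\[
\|z\|_{X^\sigma_\mu}^2=\int\big(z^2+r^2|\nabla z|^2+r^4|\nabla^2z|^2\big)\frac{dx}{\varrho^2r^3},\qquad
\|f\|_{Y^\sigma_\mu}^2=\int r^4f^2\frac{dx}{\varrho^2r^3}.
\]
We omit the subscript when $\mu=0$, in which case $\varrho=r^\sigma$. Sobolev embedding on annuli gives
\begin{equation}\label{sob}
|z|\le C\varrho\,\|z\|_{X^\sigma_\mu}.
\end{equation}
On a domain $\Omega$ with marked points $p_1,\dots,p_k$, we let $r$ be a positive smooth function on $\bar\Omega\setminus\{p_i\}$ that equals $|x-p_i|$ near $p_i$. Elements of $X^\sigma_\mu(\Omega)$ are required to vanish on $\p\Omega$. No boundary condition is imposed in $X^\sigma_\mu(B_\rho)$.

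We use the following standard facts \cite{LM,KMR}. Suppose that $r^2V$ tends at a power rate to a constant $\theta$ at an end, that is, at a marked point or at infinity. The \textbf{indicial roots} of $\Delta+V$ at that end are the solutions $\xi$ of
\[
\xi(\xi+1)=j(j+1)-\theta,\qquad j=0,1,2,\dots.
\]
If at each end the exponent of the weight is not the real part of an indicial root, then $\Delta+V:X\to Y$ is Fredholm. If the exponent varies without meeting such a real part, the index does not change. In that case, a solution that lies in the larger space $X$ near the end, with right-hand side in the smaller space $Y$, lies in the smaller space $X$.

For $\theta=2$ the roots are
\begin{equation}\label{roots}
\gamma,\ \bar\gamma\quad(j=0);\qquad 0,\ -1\quad(j=1);\qquad \gamma_j,\ -1-\gamma_j\quad(j\ge2),
\end{equation}
where $\gamma_j\ge(\sqrt{17}-1)/2>3/2$. So no real part lies in $(0,3/2]$.

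\section{The Fredholm index of the Jacobi operator}\label{s:index}
We begin with the model operators $L_\mu=\Delta+e^{U_\mu}$.

\begin{lem}\label{model}
For $0<\sigma\le3/2$ there is a constant $C$, independent of $\mu\ge0$, such that
\[
\|z\|_{X^\sigma_\mu(\R^3)}\le C\|L_\mu z\|_{Y^\sigma_\mu(\R^3)}\qquad\text{for all }z\in X^\sigma_\mu(\R^3).
\]
\end{lem}
\begin{proof}
By scaling we may take $\mu\in\{0,1\}$. Both operators are Fredholm. This follows from \eqref{roots} and, for $\mu=1$, from the fact that the indicial roots at the origin are integers. So it suffices to prove injectivity. For $\mu=0$ this is clear by separation of variables.

Let $L_1z=0$. By \eqref{sob}, $z$ extends smoothly across the origin with $z(0)=0$ and $\nabla z(0)=0$. Let $f(r)$ be its coefficient along a spherical harmonic of degree $j$. Then $f$ is a multiple of the solution of the radial equation that behaves like $r^j$ at $0$. Hence $f=0$ if $j\le1$.

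Let $j\ge2$. Since $f=O(r^\sigma)$ at infinity and $\sigma<\gamma_j$, we have $f=O(r^{-1-\gamma_j})$. The function $-U'$ is a positive solution of the radial equation for $j=1$. It is comparable to $r$ at $0$ and to $1/r$ at infinity. Thus $f/U'$ tends to zero at both ends. It has no positive maximum or negative minimum, because $j(j+1)>2$. So $f=0$.
\end{proof}

\begin{cor}\label{local}
There is $\eps_0>0$ with the following property. Let $\sigma\in\{\frac12,\frac32\}$ and $0\le\mu\le1$, and let $z\in X^\sigma_\mu(B_\rho)$ solve $\Delta z+(1+q)e^{U_\mu}z=f$ with $|q|\le\eps_0$. Then
\[
\|z\|_{X^\sigma_\mu(B_{\rho/2})}\le C(\rho)\big(\|f\|_{Y^\sigma_\mu(B_\rho)}+\|z\|_{L^2(B_\rho\setminus B_{\rho/4})}\big).
\]
\end{cor}
\begin{proof}
Apply Lemma \ref{model} to a cutoff of $z$. The term containing $q$ is absorbed by \eqref{Ubd}, and the commutator is controlled by interior estimates.
\end{proof}

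\begin{lem}\label{decay}
Let $w$ solve \eqref{eq} in a punctured ball about $0$. If $v=w-S$ lies in $X^{1/2}$ near $0$, then it lies in $X^{3/2}$ near $0$, and $|\nabla^mv|\le C_mr^{3/2-m}$ for all $m$. This applies in particular if $v=O(r)$.
\end{lem}
\begin{proof}
We have $L_0v=O(r^{-2}v^2)$. By \eqref{sob} the right-hand side lies in $Y^1$, so $v\in X^1$. It then lies in $Y^{3/2}$, so $v\in X^{3/2}$. The remaining assertions follow from \eqref{sob} and scaled interior estimates.
\end{proof}

Now let $w$ be a solution on $\Omega$ with singular points $p_1,\dots,p_k$, and let $L=\Delta+e^w$. Choose cutoff functions $\chi_0,\dots,\chi_k$ on $\bar\Omega$ with disjoint supports, such that $\chi_0=1$ near $\p\Omega$ and $\chi_i=1$ near $p_i$ for $i\ge1$.

\begin{defn}\label{aug}
The augmented Jacobi operator $D:X^{1/2}(\Omega)\times\R\times(\R^3)^k\to Y^{1/2}(\Omega)$ is
\[
D(z,s,b)=L\Big(z+s\chi_0-\sum_{i=1}^k\chi_i\,b_i\cdot\nabla w\Big).
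\]
The solution is \textbf{nondegenerate} if $D$ is surjective.
\end{defn}

Since $L\nabla w=0$, the terms containing $s$ and $b$ vanish near the singular points. The range of $D$ does not depend on the cutoffs.

\begin{prop}\label{index}
The operator $D$ is Fredholm of index $1-k$.
\end{prop}
\begin{proof}
We must show that $L:X^\sigma(\Omega)\to Y^\sigma(\Omega)$ has index $-4k$ for $\sigma=1/2$. By \eqref{roots} we may take $\sigma=3/2$ instead. The number $\frac32\cdot\frac52$ lies in none of the intervals $[j(j+1)-2,\,j(j+1)]$. So $\Delta+\tau e^w$, $0\le\tau\le1$, is a continuous path of Fredholm operators from $\Delta$ to $L$.

The Laplacian is injective on $X^{3/2}(\Omega)$. For $f\in Y^{3/2}$, the Dirichlet solution of $\Delta z=f$ is, near each $p_i$, the sum of an affine function and an element of $X^{3/2}$. All affine functions occur in this way. Hence the range of $\Delta$ has codimension $4k$.
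\end{proof}

\section{Meagerness of domains with degenerate solutions}\label{s:meager}
\subsection{Charts}
Fix a solution $(\ell,w)$ on $\Omega$ with $k$ singular points. For $\zeta\in C^\infty(\p\Omega)$, let $Z_\zeta$ be a vector field supported near $\p\Omega$ that equals $\zeta\nu$ on $\p\Omega$. We obtain it by extending along normals and cutting off. For small $b$ and $\zeta$, the map
\[
\Phi(x)=x+\sum_{i=1}^k\chi_i(x)b_i+Z_\zeta(x)
\]
is a diffeomorphism onto a domain $\Omega_\zeta$, and it is a translation near each $p_i$. The domains $\Omega_\zeta$ parametrize a neighborhood of $\Omega$ in $\cD$. Let $\Delta_\Phi$ be the pull-back of the Laplacian by $\Phi$. For $y=(z,s,b)$ in the domain of $D$, set
\begin{equation}\label{F}
F(y;\zeta)=\Delta_\Phi\tilde w+e^{\tilde w}\in Y^{1/2}(\Omega),\qquad\tilde w=w+z+s\chi_0 .
\end{equation}
By \eqref{sob}, $F$ is analytic in $y$ and in finite-dimensional families of $\zeta$. Both $F$ and its derivatives are continuous in $\zeta$. At the origin,
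\[
\p_yF=D,\qquad \p_\zeta F[\zeta]=-L(Z_\zeta\cdot\nabla w).
\]
By Lemma \ref{decay}, a zero of $F$ gives a solution $\tilde w\circ\Phi^{-1}$ on $\Omega_\zeta$, with boundary value $\ell+s$ and singular points $p_i+b_i$. This solution is nondegenerate exactly when $\p_yF$ is surjective at that zero.

Let $\mathcal M_k$ be the set of all solutions with $k$ labelled singular points on all domains in $\cD$. Extend $w$ by $\ell$ outside $\Omega$. We give $\mathcal M_k$ the separable metrizable topology induced by
\[
\Big(\Omega,\ \ell,\ (p_i),\ w-\sum_iS(\cdot-p_i)\Big)\in\cD\times\R\times(\R^3)^k\times C^0_{\rm loc}(\R^3).
\]
The zeros of $F$ in any neighborhood of the origin cover a neighborhood of $w$ in $\mathcal M_k$. Indeed, along a sequence converging to $w$ we have $s,b,\zeta\to0$ and $z\to0$ uniformly. Then $z\to0$ in $X^{1/2}$, by Corollary \ref{local} near the $p_i$ and by elliptic estimates elsewhere.

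\subsection{The local Sard--Smale theorem}
\begin{lem}\label{trans}
There is a finite-dimensional space $\Psi\subset C^\infty(\p\Omega)$ such that $(y,\zeta)\mapsto Dy-L(Z_\zeta\cdot\nabla w)$, with $\zeta\in\Psi$, is surjective.
\end{lem}
\begin{proof}
The range of $D$ is closed and has finite codimension. So it suffices to show that a functional on $Y^{1/2}$ vanishes if it annihilates this range and all $L(Z_\zeta\cdot\nabla w)$. Write the functional as $f\mapsto\int_\Omega\phi f$. Since it annihilates $L(X^{1/2})$, the function $\phi$ is smooth on $\bar\Omega\setminus\{p_i\}$, solves $L\phi=0$, and vanishes on $\p\Omega$. Green's formula gives
\[
0=\int_\Omega\phi\,L(Z_\zeta\cdot\nabla w)=-\int_{\p\Omega}\zeta\,\p_\nu w\,\p_\nu\phi\qquad\text{for all }\zeta .
\]
As $\p_\nu w<0$, we get $\p_\nu\phi=0$. Unique continuation in the connected set $\Omega\setminus\{p_i\}$ gives $\phi=0$.
\end{proof}

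\begin{prop}\label{sard}
Every element of $\mathcal M_k$ has a neighborhood $\mathcal N$ such that the domains carrying a degenerate solution in $\mathcal N$ form a nowhere dense subset of $\cD$.
\end{prop}
\begin{proof}
Take a small closed ball $\{\|y\|\le\eta\}$ and a small open neighborhood $\mathcal V$ of $\zeta=0$. We may assume that the derivative of $F$ in the directions $(y,\Psi)$ is surjective on a neighborhood of their product. Let $\mathcal B$ be the set of $\zeta\in\mathcal V$ for which $F(\cdot\,;\zeta)$ has a degenerate zero in the ball.

Since $D$ is Fredholm, $\|y\|\le C\|Dy\|+\|Ky\|$ for some compact operator $K$. If $\eta$ and $\mathcal V$ are small, it follows that
\[
\|y-y'\|\le C\|F(y;\zeta)-F(y';\zeta)\|+C\|K(y-y')\|.
\]
So if $\zeta_j\to\zeta$ in $\mathcal V$, any sequence of zeros of $F(\cdot\,;\zeta_j)$ in the ball has a convergent subsequence. Surjectivity is an open condition, and hence $\mathcal B$ is closed in $\mathcal V$.

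Fix $\zeta\in\mathcal V$. The zeros of $(y,\psi)\mapsto F(y;\zeta+\psi)$, for small $\psi\in\Psi$, form a smooth finite-dimensional manifold. By Sard's theorem, almost every $\psi$ is a regular value of its projection to $\Psi$. For such $\psi$, the operator $\p_yF$ is surjective at all zeros, so $\zeta+\psi\notin\mathcal B$. Thus $\mathcal B$ has empty interior.
\end{proof}

\begin{proof}[Proof of Theorem \ref{principle}]
The index is given by Proposition \ref{index}. Countably many of the neighborhoods in Proposition \ref{sard} cover $\bigcup_k\mathcal M_k$. So all solutions on a generic domain are nondegenerate. A surjective Fredholm operator has nonnegative index, which forces $k\le1$.
\end{proof}

\section{Classical solutions near a singular solution}\label{s:glue}
\begin{prop}\label{glue}
Let $(\ell_*,w_*)$ be a nondegenerate solution on $\Omega$ with one singular point. There is a continuous family of classical solutions $(\ell_\mu,w_\mu)$ of scale $\mu$, defined for small $\mu>0$, with the following properties.
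\begin{enumerate}
\item As $\mu\to0$, $w_\mu\to w_*$ smoothly away from the singular point.
\item A sequence of classical solutions that converges to $(\ell_*,w_*)$ as in Theorem \ref{compact} eventually belongs to this family.
\item $\ell_\mu=\ell_*+\mu^{1/2}\Rea(c\mu^{-i\beta})+o(\mu^{1/2})$ for some $c\in\mathbb C\setminus\{0\}$.
\end{enumerate}
\end{prop}
\begin{proof}
Translate the singular point to $0$. Write $\chi=\chi_1$, $v_*=w_*-S$, $X_\mu=X^{1/2}_\mu(\Omega)$ and $Y_\mu=Y^{1/2}_\mu(\Omega)$. Define $F_\mu:X_\mu\times\R\times\R^3\to Y_\mu$ near the origin by \eqref{F}, with $\zeta=0$ and with $w$ replaced by
\[
w^\mu=w_*+\chi(U_\mu-S).
\]

\emph{Step 1: the error.} Near $0$ we have $F_\mu(0)=(e^{U_\mu}-e^S)(e^{v_*}-1)$. By \eqref{Ubd}, this region contributes to $\|F_\mu(0)\|^2_{Y_\mu}$ at most
\[
C\int\frac{\mu}{r+\mu}\,v_*^2\,\frac{(r+\mu)^2}{r^6}\,dx\le C\mu\int\frac{v_*^2}{r^6}\,dx .
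\]
The last integral is finite by Lemma \ref{decay}. Elsewhere $F_\mu(0)=O(\mu^{1/2})$, by \eqref{Uasy}. Hence $\|F_\mu(0)\|_{Y_\mu}\le C\mu^{1/2}$.

\emph{Step 2: uniform invertibility.} We claim that $D_\mu=dF_\mu(0)$ satisfies $\|y\|\le C\|D_\mu y\|_{Y_\mu}$ for small $\mu$. Otherwise there are $\mu_j\to0$ and $y_j=(z_j,s_j,b_j)$ of norm one with $\|D_{\mu_j}y_j\|\to0$. Along a subsequence, $(s_j,b_j)$ converges, and $z_j$ converges weakly in $H^2$ away from $0$. By lower semicontinuity the limit $y$ lies in the domain of $D$, and $Dy=0$. The operator $D$ is surjective of index zero, so $y=0$.

Elliptic estimates now give $z_j\to0$ in $H^2$ away from $0$. In a small fixed ball, $e^{w^\mu}=e^{v_*}e^{U_\mu}$ with $|e^{v_*}-1|\le\eps_0$. So Corollary \ref{local} gives $\|z_j\|_{X_{\mu_j}}\to0$, a contradiction.

For fixed $\mu>0$, the spaces $X_\mu$ and $Y_\mu$ are $X^{3/2}$ and $Y^{3/2}$ with equivalent norms. Since $e^{w^\mu}$ is bounded, $\Delta+e^{w^\mu}$ is a compact perturbation of $\Delta$, which has index $-4$. Thus $D_\mu$ has index zero, and it is invertible with a uniform bound.

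\emph{Step 3: existence and uniqueness.} By \eqref{Ubd} and \eqref{sob}, $dF_\mu$ is Lipschitz near the origin, uniformly in $\mu$. By the contraction principle, there is $\eta>0$ such that for small $\mu$ the map $F_\mu$ has exactly one zero $y_\mu=(z_\mu,s_\mu,b_\mu)$ of norm at most $\eta$. It depends continuously on $\mu>0$, and
\begin{equation}\label{size}
\|y_\mu\|\le C\mu^{1/2}.
\end{equation}
The corresponding function $\tilde w$ is bounded, so it defines a classical solution $w_\mu$ with $\ell_\mu=\ell_*+s_\mu$. Property (1) follows from \eqref{size}.

Near $0$ we have $\tilde w=U_\mu+v_*+z_\mu$. By \eqref{sob}, the origin is a critical point of $\tilde w$ with value $-2\log\mu$. After rescaling by $\mu$, these functions converge to $U$ in $C^2_{\rm loc}$, and they stay within a bounded distance of $U$. So the origin is the global maximum for small $\mu$, and the scale of $w_\mu$ is $\mu$.

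Now take a sequence as in (2), with $x_j$ and $\mu_j$ as in \eqref{profile}. Put $b_j=x_j$, $s_j=\ell_j-\ell_*$ and $z_j=w_j\circ\Phi-w^{\mu_j}-s_j\chi_0$. Then $z_j\to0$ smoothly away from $0$. Near $0$, the function $z_j+v_*$ is smooth and vanishes to second order, so $z_j\in X_{\mu_j}$. By \eqref{profile}, in a small fixed ball
\[
\Delta z_j+(1+q_j)e^{U_{\mu_j}}z_j=-F_{\mu_j}(0),\qquad|q_j|\le\eps_0 .
\]
Corollary \ref{local} gives $\|z_j\|_{X_{\mu_j}}\to0$. Thus $(z_j,s_j,b_j)=y_{\mu_j}$ for large $j$, which proves (2).

\emph{Step 4: the oscillation.} By Lemma \ref{decay}, $L(\chi r^\gamma)=O(r^{-1})$, and so it lies in $Y^{1/2}$. Let $(z,c,b)$ be the complex solution of
\[
D(z,c,b)=-L(\chi Br^\gamma).
\]
Suppose that $\mu_j\to0$ and $\mu_j^{-i\beta}\to\tau$. By \eqref{Uasy}, $\mu_j^{-1/2}(U_{\mu_j}-S)\to\Rea(\tau Br^\gamma)$ smoothly away from $0$. By \eqref{size}, a subsequence of $\mu_j^{-1/2}y_{\mu_j}$ converges, as in Step 2, to some $y$ in the domain of $D$. Dividing the equation $F_{\mu_j}(y_{\mu_j})=0$ by $\mu_j^{1/2}$ and passing to the limit, we get $Dy=-L(\chi\Rea(\tau Br^\gamma))$. Hence $y=\Rea(\tau(z,c,b))$. This proves the expansion in (3).

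Suppose that $c=0$. Then $J=\chi Br^\gamma+z-\chi\,b\cdot\nabla w_*$ solves $LJ=0$ and vanishes on $\p\Omega$. Green's formula for $J$ and $\bar J$ gives $\operatorname{Im}\int_{\p B_r}\bar J\p_rJ=0$ for small $r$. On the other hand, by \eqref{sob}, Lemma \ref{decay} and interior estimates,
\[
J=Br^\gamma+\frac{2\,b\cdot\omega}{r}+O(r^{1/2}),
\]
and the remainder has gradient $O(r^{-1/2})$. The first two terms are orthogonal on spheres. The second term alone contributes a real number to $\int_{\p B_r}\bar J\p_rJ$. All terms containing the remainder contribute $O(r^{1/2})$. Therefore
\[
\operatorname{Im}\int_{\p B_r}\bar J\p_rJ\longrightarrow4\pi\beta|B|^2\ne0\qquad\text{as }r\to0,
\]
a contradiction.
\end{proof}

\section{Proof of main results}\label{s:proof}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega$ be a domain on which all solutions are nondegenerate, as in Theorem \ref{principle}. By the analytic implicit function theorem, $\cS=\cS(\Omega)$ is a one-dimensional real-analytic manifold. Each singular solution has one singular point, and Proposition \ref{glue} attaches an arc to it. These arcs are open in $\cS$, by invariance of domain.

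Arcs attached to different singular solutions are disjoint. Indeed, both are parametrized by the scale. The set of $\mu$ at which they agree is therefore open and closed in their common interval of definition. If it is nonempty, the two limits coincide.

Suppose that there are infinitely many singular solutions. Choose one point on the arc of each of countably many of them, with scales tending to zero. By Theorem \ref{compact} and Proposition \ref{glue}(2), infinitely many of these points lie on a single arc, which is impossible. So there are finitely many singular solutions, say $N$. The same two results show that all classical solutions of sufficiently small scale lie on the $N$ arcs. With Proposition \ref{glue}(3), this proves (2).

If $(\lambda_j,u_j)\in\cS$ and $\lambda_j\to0$, then $u_j$ is bounded by Theorem \ref{compact}, and so $u_j\to0$. By the implicit function theorem at $(0,0)$, the solutions with small $\lambda$ form one more open arc, parametrized by $\lambda$. The complement of these $N+1$ arcs in $\cS$ is compact. So $\cS$ has finitely many components and exactly $N+1$ ends. Every noncompact component has two ends. Hence $N$ is odd, and the component starting at $(0,0)$ ends in one of the $N$ arcs. This proves (1) and (3).

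By (2), $\lambda-\lambda_i$ changes sign infinitely often along the $i$-th arc. So there are infinitely many classical solutions at $\lambda=\lambda_i$. Every other level set of $\lambda$ in $\cS$ is compact. By analyticity it is finite, unless $\lambda$ is constant on a compact component of $\cS$.

On such a component, consider a point where $\int_\Omega e^w$ is maximal. A nonzero tangent vector $\phi$ there satisfies $L\phi=0$, $\phi=0$ on $\p\Omega$, and $\int_\Omega e^w\phi=0$. The range of $D$ is spanned by $L(H^2\cap H^1_0)$ and $L1=e^w$. So $\phi$ annihilates it, contrary to nondegeneracy. This proves (4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{exist}]
By Leray--Schauder continuation \cite{Ra}, the connected set of solutions starting at $(0,0)$ is unbounded in $[0,\infty)\times C(\bar\Omega)$. Testing \eqref{G} with the first Dirichlet eigenfunction shows that $\lambda$ is bounded. So $\max u$ is unbounded, and Theorem \ref{compact} applies.
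\end{proof}

\appendix
\section{Almost homogeneous solutions and rigidity at infinity}\label{a:hom}
All solutions in this appendix are smooth. We call $x_0$ a \textbf{concentration point} of a sequence $w_j$ if the sequence is not bounded above on any neighborhood of $x_0$.

We will use the following point selection. Let $y_j\to x_0$ with $w_j(y_j)\to\infty$, and put $\rho_j=e^{-w_j(y_j)/4}$. Let $x_j$ maximize $(\rho_j-|x-y_j|)e^{w_j(x)/2}$. Then $x_j\to x_0$, and
\begin{equation}\label{pick}
\mu_j:=e^{-w_j(x_j)/2}\to0,\qquad e^{w_j}\le4\mu_j^{-2}\ \text{ on }B_{K_j\mu_j}(x_j),\qquad K_j\to\infty .
\end{equation}
By the Harnack inequality, a subsequence of $w_j(x_j+\mu_j\cdot)+2\log\mu_j$ converges in $C^\infty_{\rm loc}$ to an entire solution $W$. By monotonicity,
\begin{equation}\label{lower}
E_j(x_j,r)\ge-C\qquad\text{for }r\ge\mu_j .
\end{equation}

\begin{lem}\label{hom}
Let $w_j$ solve \eqref{eq} in $B_{R_j}$, where $R_j\to\infty$. Suppose that $E_j(x,r)\le\Lambda$ on all balls contained in $B_{R_j}$. Put $A_j=A_j(0,1)$ and $\delta_j=E_j(0,R_j)-E_j(0,1/R_j)$, and assume that
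\[
\delta_j(1+|A_j|)\to0 .
\]
Then $w_j\to S$ in $C^\infty_{\rm loc}(\R^3\setminus\{0\})$ and $E_j(0,1)\to\Theta$.
\end{lem}
\begin{proof}
We may pass to subsequences freely. Let $v_j$ be the cylindrical form of $w_j$ about $0$. Fix a nonnegative $\eta\in C_c^\infty(\R)$ with $\int\eta=1$.

\emph{Step 1: the limit measure.} By \eqref{mono}, $\iint(\p_tv_j)^2\le\delta_j$ on compact sets. By \eqref{MA} and the monotonicity of $rM_j(0,r)$, we have $M_j(0,r)\to8\pi$ for all $r>0$. The bound on $E_j$ then gives
\begin{equation}\label{grad}
\int_{B_r}|\nabla w_j|^2\le C(r)(1+|A_j|).
\end{equation}
By \eqref{cyl}, the average $\bar v_j=\int\eta v_j\,dt$ satisfies
\[
-\Delta\bar v_j=\int\eta e^{v_j}dt-2+\int(\eta-\eta')\p_tv_j\,dt .
\]
The right-hand side is bounded in $L^1(\Sp)$, and the mean of $\bar v_j-A_j$ tends to zero. So $\bar v_j-A_j$ is precompact in $L^2(\Sp)$. Since $\p_tv_j\to0$ in $L^2_{\rm loc}$, we obtain
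\[
v_j-A_j\to h(\omega)\ \text{ in }L^2_{\rm loc},\qquad e^{v_j}\,dt\,d\omega\rightharpoonup dt\otimes m,\qquad-\Delta h+2=m .
\]
Here $m$ is a nonnegative measure on $\Sp$ of mass $8\pi$. In polar coordinates, $e^{w_j}dx\rightharpoonup dr\otimes m$.

\emph{Step 2: concentration produces an atom of mass $4\pi$.} Let $x_0\ne0$ be a concentration point, and put $q=x_0/|x_0|$. Choose $x_j$ as in \eqref{pick}. By \eqref{lower}, \eqref{MA} and Fatou's lemma,
\[
\int_0^{|x_0|/2}\Big(\frac{(dr\otimes m)(B_\rho(x_0))}{\rho}-8\pi\Big)^2\frac{d\rho}{\rho}<\infty .
\]
The quotient tends to $2m(\{q\})$ as $\rho\to0$, by dominated convergence. Hence $m(\{q\})=4\pi$.

So the nonzero concentration points lie on at most two rays. Away from these rays $e^{v_j}$ is locally bounded, and $v_j-A_j\to h$ in $C^1_{\rm loc}$. In particular, we may assume that $e^{A_j}\to\kappa<\infty$, and then $m=\kappa e^h$ away from the atoms.

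\emph{Step 3: there is no such atom.} We adapt the Pohozaev proof of mass quantization for the planar Liouville equation; compare \cite{LS,BT}. Suppose that $m(\{q\})=4\pi$, and let $d$ be the distance to $q$. Then $h\ge-2\log d-C$, so $e^h$ is not integrable near $q$, and $\kappa=0$. It follows that $h+2\log d$ is $C^1$ near $q$.

Let $G=\{d<\eps\}$ for a small $\eps$. The field $Z=\nabla(\omega\cdot q)$ is conformal, with $\operatorname{div}Z=-2\,\omega\cdot q$. On $\p G$ it equals $-(\sin\eps)n$, where $n$ is the outer normal. Multiply \eqref{cyl} by $\eta\,Z\cdot\nabla v_j$ and integrate over $\R\times G$. The terms with $t$-derivatives become
\[
\iint(\eta-\eta')\,\p_tv_j\,Z\cdot\nabla v_j-\frac12\iint\eta\,Z\cdot\nabla(\p_tv_j)^2 .
\]
By \eqref{grad}, the first integral is $O\big(\delta_j^{1/2}(1+|A_j|)^{1/2}\big)$, which tends to zero. The second tends to zero after an integration by parts in $G$, because $\p_tv_j\to0$ in $L^2_{\rm loc}$ and locally uniformly on $\R\times\p G$. Since $Z$ is conformal and $\Sp$ has dimension two, the Laplacian contributes only a boundary term. We integrate the last two terms of \eqref{cyl} by parts and let $j\to\infty$. This gives
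\[
-\frac{\sin\eps}2\int_{\p G}\big((\p_nh)^2-(\p_\tau h)^2\big)+2\int_G\omega\cdot q\,dm-2\int_GZ\cdot\nabla h=0,
\]
where $\tau$ is the unit tangent of $\p G$. As $\eps\to0$, the three terms tend to $-4\pi$, $8\pi$ and $0$. This is a contradiction.

\emph{Step 4: the limit is radial.} There are now no nonzero concentration points. So $m=\kappa e^h$ with $\kappa>0$, and $v_j$ converges smoothly to a solution $v(\omega)$ of $\Delta v+e^v=2$. The metric $\frac12e^vg_{\Sp}$ has curvature one, so it is the pull-back of $g_{\Sp}$ by a conformal map. Hence
\[
v=\log2-2\log\big(\sqrt{1+|b|^2}+b\cdot\omega\big)\qquad\text{for some }b\in\R^3 .
\]
We have $\int\nabla v=2\int v\,\omega=\int e^v\omega$. So \eqref{flux} reduces to
\[
\int_{\Sp}\big(2v+\tfrac12|\nabla v|^2\big)\omega=0 .
\]
If $b\cdot\omega>0$, the function in parentheses is strictly smaller at $\omega$ than at $-\omega$. Taking the scalar product with $b$, we conclude that $b=0$. Thus $w_j\to S$, and $E_j(0,1)\to\Theta$ by \eqref{ham}.
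\end{proof}

We record how the smallness hypothesis of Lemma \ref{hom} will be met. Suppose that $|E|\le C$ and $|A|\le C\sqrt T$ on an interval of length $T$ in the variable $\log r$. Divide the interval into $\lfloor T^{3/4}\rfloor$ equal parts. On one of them, the increment $\delta$ of $E$ satisfies
\begin{equation}\label{window}
\delta\,(1+|A|)\le CT^{-1/4}.
\end{equation}
The length of this part tends to infinity with $T$.

\begin{cor}\label{neck}
Given $\Lambda$ and $\eps\in(0,1)$, there is $\delta\in(0,1)$ with the following property. Let $r_1\le r_2$, and let $w$ solve \eqref{eq} in $B_{r_2/\delta}$, with $E\le\Lambda$ on all sub-balls. Suppose that
\[
E(0,r_2/\delta)-E(0,\delta r_1)\le\delta,\qquad|A(0,r_1)|\le2 .
\]
Then $|w-S|\le\eps$ for $r_1\le|x|\le r_2$.
\end{cor}
\begin{proof}
For $r\in[r_1,r_2]$ and small $\delta$, Lemma \ref{hom} shows that $|A(0,r)|\le2$ implies $|w-S|\le\eps$ on $\p B_r$. The latter implies $|A(0,r)|\le1+\log2<2$. The result follows by continuity in $r$.
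\end{proof}

The last step of the next proof uses moving planes \cite{GNN}. For power nonlinearities with slow decay, a symmetry theorem of this type is due to H.~Zou \cite{Zou}.

\begin{prop}\label{rigid}
Let $W$ solve \eqref{eq} in $\R^3$, with $E(x,r)\le\Lambda$ for all $x$ and $r$. Then $W=U_\mu(\cdot-p)$ for some $\mu>0$ and $p\in\R^3$.
\end{prop}
\begin{proof}
\emph{Step 1: decay.} The function $E(0,r)$ is bounded for $r\ge1$, so $|A(0,e^t)|\le C(1+\sqrt t)$ by \eqref{MA}. By \eqref{window} and Lemma \ref{hom}, $A(0,r)\to\log2$ along a sequence $r\to\infty$. Let $v$ be the cylindrical form of $W$. Corollary \ref{neck} shows that $y=v-\log2$ tends to zero uniformly as $t\to\infty$.

Let $P(t)=\sup_{[t,\infty)\times\Sp}|y|$. We claim that for some $T$ we have $P(t+T)\le P(t)/2$ for all $t\ge T$. Otherwise there are $t_j\ge j$ and $s_j\ge t_j+j$ with $\sup|y(s_j,\cdot)|>P(t_j)/2$. A subsequence of $y(s_j+\cdot,\cdot)/P(t_j)$ converges in $C^1_{\rm loc}(\R\times\Sp)$ to a bounded nonzero solution $\hat y$ of
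\[
\hat y_{tt}+\hat y_t+\Delta\hat y+2\hat y=0 .
\]
By \eqref{roots}, $\hat y=b\cdot\omega$. The linearization of \eqref{flux} is $\int_{\Sp}(\hat y_t+\hat y)\omega=0$, which forces $b=0$. This proves the claim. Hence, for some $\kappa\in(0,1)$,
\begin{equation}\label{Wdec}
|W-S|+r|\nabla(W-S)|\le Cr^{-\kappa}\qquad\text{for }r\ge1 .
\end{equation}

\emph{Step 2: a maximum principle near infinity.} For $h\ge0$, let $H_h=\{x_1>h\}$, let $x^h$ be the reflection of $x$ in $\p H_h$, and put
\[
f_h(x)=W(x)-W(x^h),\qquad g(x)=(x_1-h)|x-he_1|^{-1-\kappa/2}.
\]
In $H_h$ we have $S(x)\le S(x^h)$. So \eqref{Wdec} gives $f_h\le C_h(x_1-h)r^{-1-\kappa}=o(g)$ at infinity. Put $c=\frac\kappa2(1-\frac\kappa2)$. Then
\[
-\Delta g=\frac{(2+c)g}{|x-he_1|^2}\ge\frac{(2+c)g}{r^2}\ \text{ in }H_h,\qquad-\Delta f_h\le e^Wf_h\ \text{ where }f_h>0 .
\]
Fix $R$ such that $e^W<(2+c)r^{-2}$ for $r\ge R$.

Suppose that $f_h\le0$ in $H_h\cap\bar B_R$. For $\eps>0$, the function $\phi=(f_h-\eps g)^+$ on $H_h$ has bounded support. It vanishes on $\p H_h$, in $B_R$, and near $he_1$. Testing the two inequalities above gives
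\[
\int\frac{2+c}{r^2}\phi^2\le\int|\nabla\phi|^2\le\int e^W\phi^2 .
\]
So $\phi=0$, and therefore $f_h\le0$ in all of $H_h$.

\emph{Step 3: symmetry.} By Step 2, $f_h\le0$ for $h\ge R$. Let $h_0\ge0$ be the least number such that $f_h\le0$ for all $h\ge h_0$. Suppose that $h_0>0$ and $f_{h_0}\not\equiv0$. The strong maximum principle and Hopf's lemma give $f_h\le0$ in $H_h\cap\bar B_R$ for $h$ near $h_0$. By Step 2, this contradicts the choice of $h_0$.

So either $W$ is symmetric about $\{x_1=h_0\}$, or $h_0=0$. The same holds in the direction $-e_1$. If $h_0=0$ in both directions, then $W$ is symmetric about $\{x_1=0\}$. In all cases $W$ is symmetric about a plane orthogonal to $e_1$. Since $W\to-\infty$ at infinity, Hopf's lemma shows that $W$ decreases strictly away from this plane. The direction $e_1$ was arbitrary, so $W$ is radial about its maximum point.
\end{proof}

\section{Compactness of classical solutions}\label{a:comp}
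Let $\Omega\in\cD$ and $(\lambda,u)\in\cS(\Omega)$. As noted above, $\lambda\le C$. The Pohozaev identity reads
\[
\int_\Omega|\nabla u|^2+\int_{\p\Omega}(x\cdot\nu)u_\nu^2=6\lambda\int_\Omega(e^u-1),
\]
and $x\cdot\nu\ge c>0$. Since $\int|\nabla u|^2=\lambda\int ue^u$, we get $\int ue^u\le6\int e^u\le C+\frac12\int ue^u$. Hence
\begin{equation}\label{apriori}
\int_\Omega|\nabla u|^2+\int_\Omega e^u+\int_{\p\Omega}u_\nu^2\le C(\Omega).
\end{equation}
Now let $(\lambda_j,u_j)$ be as in Theorem \ref{compact}, and put $w_j=u_j+\ell_j$.

\begin{lem}\label{bdry}
The sequence $w_j$ has no concentration point on $\p\Omega$.
\end{lem}
\begin{proof}
Suppose that it has one. Select $x_j$ and $\mu_j$ as in \eqref{pick}, with all balls intersected with $\bar\Omega$. Then $d_j=\operatorname{dist}(x_j,\p\Omega)\to0$ and $u_j(x_j)\to\infty$.

Suppose first that $d_j/\mu_j$ is bounded along a subsequence. The functions $u_j(x_j+\mu_j\cdot)/u_j(x_j)$ take values in $[0,1+o(1)]$, and their Laplacians tend to zero locally uniformly. They subconverge in $C^1_{\rm loc}$, up to the boundary, to a harmonic function in a half-space. The limit vanishes on the boundary and attains its maximum $1$, which is impossible. So $d_j/\mu_j\to\infty$, and \eqref{lower} gives $E_j(x_j,d_j/2)\ge-C$.

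We drop the index $j$, center all balls at $x=x_j$, and put $T=\log(2/d)$. Extend $u$ by zero, let $\bar u(r)$ be its mean over $\p B_r$, and set
\[
A(r)=\bar u(r)+\ell+2\log r,\qquad\tilde E(r)=\frac1r\int_{B_r}\Big(\tfrac12|\nabla u|^2-\lambda(e^u-1)\Big)+8\pi A(r).
\]
Then $\tilde E(d/2)\ge-C$, and $\tilde E(1)\le C$ by \eqref{apriori}. The Pohozaev identity on $B_r\cap\Omega$ gives, for almost every $r$,
\[
\tilde E'-8\pi A'=\frac1r\int_{\p B_r}u_r^2-\frac{2}{r^2}\int_{B_r}\lambda(e^u-1)+\frac1{2r^2}\int_{\p\Omega\cap B_r}\big((y-x)\cdot\nu\big)u_\nu^2 .
\]
The equation gives $\int_{B_r}\lambda(e^u-1)\le-\int_{\p B_r}u_r+\int_{\p\Omega\cap B_r}|u_\nu|$. Therefore
\[
\tilde E'\ge\frac1r\int_{\p B_r}\Big(u_r+\frac2r\Big)^2-\frac1{r^2}\int_{\p\Omega\cap B_r}\Big(2|u_\nu|+\tfrac12|y-x|u_\nu^2\Big).
\]
By \eqref{apriori} and the bound $\int_{\p\Omega}|y-x|^{-2}\le CT$, the integral in $r$ of the last term is at most
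\[
\int_{\p\Omega}\Big(\frac{2|u_\nu|}{|y-x|}+\tfrac12u_\nu^2\Big)\le C\sqrt T .
\]
Hence $\int_{d/2}^1(rA')^2\,dr/r\le C\sqrt T$, and so $|A(1)-A(d/2)|\le CT^{3/4}$. It follows that $\bar u(d/2)\ge2T-CT^{3/4}$.

Since $u$ is nonnegative and superharmonic in $\Omega$, we get $u\ge cT$ in $B_{d/4}$. After rescaling by $d$, the domains converge to a half-space. So Hopf's lemma, with uniform constants, gives $|u_\nu|\ge cT/d$ on $\p\Omega\cap B_{2d}$. Then $\int_{\p\Omega}u_\nu^2\ge cT^2\to\infty$, contrary to \eqref{apriori}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
Pass to a subsequence along which the supremum of $w_j$ over each rational ball meeting $\Omega$ converges in $[-\infty,\infty]$. The set $\Sigma$ of concentration points is then the same for all further subsequences. By Lemma \ref{bdry}, it is a compact subset of $\Omega$. It is nonempty, since otherwise $\Delta u_j$, and hence $u_j$, would be bounded.

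\emph{Step 1: the bubble.} Fix $p\in\Sigma$, and let $\rho=\frac14\operatorname{dist}(p,\p\Omega)$. By \eqref{apriori} and monotonicity, $E_j(x,r)\le\Lambda$ for $x\in B_{2\rho}(p)$ and $r\le\rho$. Choose $x_j\to p$ and $\mu_j$ as in \eqref{pick}. By \eqref{lower} and \eqref{apriori}, $|A_j(x_j,\rho)|\le C$, and hence $\ell_j$ is bounded.

Proposition \ref{rigid} applies to the rescaled limit $W$, and shows that $W$ has a nondegenerate maximum. We move $x_j$ to the corresponding local maximum of $w_j$, and reset $\mu_j=e^{-w_j(x_j)/2}$. Then the rescaled limit is $U$, and \eqref{lower} still holds.

\emph{Step 2: the density.} By Helly's theorem, we may assume that $E_j(x_j,r)\to E_\infty(r)$ for all $r\in(0,\rho]$. We claim that $E_\infty(0+)=\Theta$. Given a large $T$, choose $j$ so large that $\mu_j<e^{-2T}$ and that $E_j(x_j,\cdot)$ is within $1/T$ of $E_\infty$ at $e^{-2T}$ and at $e^{-T}$. By \eqref{MA}, $|A_j(x_j,r)|\le C\sqrt T$ between these two radii. By \eqref{window} and Lemma \ref{hom}, there are $r_T\in[e^{-2T},e^{-T}]$ such that $E_j(x_j,r_T)\to\Theta$ as $T\to\infty$. The claim follows by monotonicity.

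\emph{Step 3: the neck.} Fix a small $\eps>0$, and let $\delta$ be given by Corollary \ref{neck}. By \eqref{Uasy} and \eqref{ham}, the quantity $E(0,r)$ for $U$ tends to $\Theta$ as $r\to\infty$. So we can choose $R$ large and $r_0$ small such that $|U-S|\le\eps$ outside $B_R$ and, for large $j$,
\[
E_j(x_j,r_0/\delta)-E_j(x_j,\delta R\mu_j)\le\delta,\qquad|A_j(x_j,R\mu_j)|\le2 .
\]
Put $v_j=w_j(x_j+\cdot)-U_{\mu_j}$. Corollary \ref{neck} and the convergence to $U$ give $|v_j|\le2\eps$ in $B_{r_0}$.

The function $v_j$ is smooth, and $v_j(0)=0$, $\nabla v_j(0)=0$. So it lies in $X^{3/2}(B_{r_0})$. It solves $\Delta v_j+(1+q_j)e^{U_{\mu_j}}v_j=0$, with $|q_j|\le C\eps\le\eps_0$. Corollary \ref{local} bounds $v_j$ in $X^{3/2}(B_{r_0/2})$, and \eqref{sob} gives \eqref{profile}.

In particular, every point of $\Sigma$ is isolated, so $\Sigma$ is finite. After finitely many further extractions, \eqref{profile} holds at all points of $\Sigma$. Away from $\Sigma$, the functions $w_j\ge\ell_j$ are locally bounded, so a subsequence converges smoothly up to $\p\Omega$. By \eqref{profile}, the limit satisfies \eqref{sing}.
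\end{proof}

\end{document}
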